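# Sharp squeezing and non-squeezing for arbitrary locally conformal symplectic diffeomorphisms of $S^1\times\mathbb R^{2n}\times S^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertelson, Chakravarthy and Sandon proved a non-squeezing theorem for compactly supported lcs Hamiltonian diffeomorphisms of $S^1\times\mathbb R^{2n}\times S^1$ and balls whose capacities are separated by an integer. We remove the integrality, Hamiltonian and support hypotheses. In every dimension, we determine exactly when a ball or cube can be squeezed into a ball, cube or cylinder, both by lcs diffeomorphisms and by contactomorphisms of $\mathbb R^{2n}\times S^1$. The answer includes a new squeezing phenomenon at large scale, which settles the cylinder case of a question of Eliashberg, Kim and Polterovich.

## 1. Introduction

### 1.1 Setting

Let $S^1=\mathbb R/\mathbb Z$. On $\mathbb C^n$, with coordinates $w_j=x_j+iy_j$, put $r_j=\pi|w_j|^2$ and $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$. The ball, cube and cylinder of capacity $a$ are
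$$B(a)=\Big\{\sum r_j<a\Big\}\ \subset\ P(a)=\{\max r_j<a\}\ \subset\ Z(a)=\{r_1<a\}.$$

Let $V_n=\mathbb C^n\times S^1$, with contact form $\alpha=dt+\lambda$. Our $t$ is $-z$ in the notation of [BCS]. Let $M_n=S^1_\theta\times V_n$, with the locally conformal symplectic (lcs) form
$$\omega=d_\eta\alpha,\qquad \eta=-d\theta,\qquad d_\eta=d-\eta\wedge .$$
An *lcs diffeomorphism* is any diffeomorphism $\varphi$ of $M_n$ with $\varphi^*\omega=e^g\omega$ for some function $g$.

Contactomorphisms are assumed to preserve the coorientation. This loses nothing in Theorem A, because $(w,t)\mapsto(\bar w,-t)$ reverses the coorientation and preserves all the sets in that theorem.

For a compact set $K\subset\mathbb C^n$ and an open set $U\subset\mathbb C^n$, consider four conditions on the pair $(K,U)$.

- **(C₀)** The time-one map of a compactly supported contact isotopy of $V_n$ sends $K\times S^1$ into $U\times S^1$.
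- **(C)** Some contactomorphism of $V_n$ sends $K\times S^1$ into $U\times S^1$.
- **(L₀)** The time-one map of a compactly supported lcs Hamiltonian isotopy of $M_n$ sends $S^1\times K\times S^1$ into $S^1\times U\times S^1$.
- **(L)** Some lcs diffeomorphism of $M_n$ sends $S^1\times K\times S^1$ into $S^1\times U\times S^1$.

A contactomorphism $f$ with $f^*\alpha=e^g\alpha$ lifts to the lcs diffeomorphism $(\theta,y)\mapsto(\theta-g(y),f(y))$. Contact isotopies lift to lcs Hamiltonian isotopies [BCS, §2]. Hence
$$(\mathrm C_0)\Rightarrow(\mathrm C)\Rightarrow(\mathrm L),\qquad(\mathrm C_0)\Rightarrow(\mathrm L_0)\Rightarrow(\mathrm L).\tag{1}$$

### 1.2 Previous results

**The lcs case.** Bertelson, Chakravarthy and Sandon [BCS, Theorem 1.4] proved that (L₀) fails for $(\overline{B(a)},B(b))$ if $b\le k\le a$ for an integer $k$. They state, as the object of future work, the expectation that (L₀) fails whenever $1\le b\le a$. They also ask whether an arbitrary lcs diffeomorphism can squeeze a large ball into a smaller one. I recall a sheaf-theoretic variant of their integer theorem due to A. Currier, and I claim no novelty for the integer obstruction to (L₀).

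**The contact case.** Eliashberg, Kim and Polterovich [EKP] proved that (C₀) fails for $(\overline{B(a)},Z(b))$ if $b\le k\le a$ for an integer $k$. They also showed that small domains can be squeezed when $n\ge2$. Chiu [Ch] and Fraser [Fr] proved that (C₀) fails for $(\overline{B(a)},B(b))$ whenever $1\le b\le a$; see also [FSZ]. Zhang [Zh] extended Chiu's obstruction to convex toric domains. All these obstructions concern compactly supported contactomorphisms. For $n=1$, contact non-squeezing at every scale is due to Eliashberg [El].

The range $m<b<a<m+1$, with $m\ge1$ an integer, was explicitly left open in [EKP, §1.1] for both targets $B(b)$ and $Z(b)$. Chiu's theorem settles the first. To my knowledge the second has remained open.

### 1.3 New results

**Theorem A.** *Let $a,b>0$. Let $K$ be $\overline{B(a)}$ or $\overline{P(a)}$, and let $U$ be $B(b)$, $P(b)$ or $Z(b)$. Then* (C₀), (C), (L₀) *and* (L) *are equivalent. Moreover:*

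1. *If $n=1$, they hold if and only if $b>a$.*
2. *If $n\ge2$ and $a<1$, they always hold.*
3. *If $n\ge2$ and $a\ge1$, they hold if and only if the corresponding inequality below is satisfied.*

| | $U=B(b)$ | $U=P(b)$ or $Z(b)$ |
|---|---|---|
| $K=\overline{B(a)}$ | $b>a$ | $b>\lfloor a\rfloor$ |
| $K=\overline{P(a)}$ | $b>na$ | $b>a$ |

Part 2 follows from [EKP] and is included for completeness.

The ball-to-ball case proves the statement expected in [BCS]. It also answers their question in the negative, since it applies to *every* lcs diffeomorphism. For $n\ge2$, the obstructions appear to be new even for contactomorphisms, because there is no hypothesis on support, isotopy class or behaviour at infinity.

The entry $b>\lfloor a\rfloor$ rests on the following construction.

**Theorem B.** *Let $n\ge2$, let $m\ge1$ be an integer, and suppose $m\le a<m+1$ and $b>m$. Then* (C₀) *holds for $(\overline{B(a)},P(b))$.*

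Thus the two cases left open in [EKP] have opposite answers, and their integer obstruction is sharp for cylinders.

For $n\ge2$, the obstructions in Theorem A come from the next result, which converts arbitrary lcs diffeomorphisms into compactly supported contact isotopies.

**Theorem C.** *Let $K\subset\mathbb C^n$ be compact, and let $U\subset\mathbb C^n$ be open and star-shaped about $0$. If* (L) *holds for $(K,U)$, then* (C₀) *holds in $V_{2n+3}$ for $(K\times D,\ U\times\mathbb C^{n+3})$, for every compact $D\subset\mathbb C^{n+3}$.*

A *convex toric domain* is a set $X=\{w:(r_1,\dots,r_n)\in\Omega\}$, where $\Omega\subset\mathbb R^n$ is nonempty, bounded, open, convex, and invariant under sign changes of the coordinates. Put
$$\delta(X)=\sup\{c:P(c)\subset X\}=\max_{r\in\overline\Omega}\min_j r_j .$$

**Theorem D.** *Let $X,X'\subset\mathbb C^n$ be convex toric domains with $B(1)\subset X$. If* (L) *holds for $(\overline X,X')$, then $\delta(X)<\delta(X')$.*

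One cannot replace diffeomorphisms by embeddings in these obstructions. The contact embeddings
$$(w,t)\mapsto\big((1+N\pi|w|^2)^{-1/2}e^{-2\pi iNt}w,\ t\big),\qquad N=1,2,\dots,$$
of [EKP] lift to lcs embeddings of all of $M_n$ into $S^1\times B(1/N)\times S^1$.

## 2. Quoted results and standard tools

For a contact manifold $V$, let $\mathcal G(V)$ be the group of time-one maps of compactly supported contact isotopies. We use four published theorems.

**Fact 1** [EKP, Theorem 1.2]. *For integers $N,k\ge1$, no element of $\mathcal G(V_N)$ sends $\overline{B(k)}\times S^1$ into $Z(k)\times S^1$.*

**Fact 2** [EKP, Theorem 1.6]. *If $N\ge2$ and $b>0$, every compact subset of $Z(1)\times S^1$ is sent into $B(b)\times S^1$ by some element of $\mathcal G(V_N)$.*

For a convex toric domain $X\subset\mathbb C^N$ defined by $\Omega$, set
$$c_k(X)=\min\Big\{\sup_{r\in\Omega}\langle v,r\rangle:\ v\in\mathbb Z_{\ge0}^N,\ \sum v_j=k\Big\}.\tag{2}$$
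These are the Gutt–Hutchings capacities. We use only the formula (2).

**Fact 3** [Zh, the theorem on the contact capacities $[c]_k$ stated in the Introduction]. *There are functions $[c]_k$, $k\ge1$, on the open subsets of $V_N$ that are monotone under inclusion and invariant under $\mathcal G(V_N)$. If $X$ is a convex toric domain containing $\overline{B(1)}$, then $[c]_k(X\times S^1)$ is the least prime that is at least $c_k(X)$.*

Domains containing $\overline{B(1)}$ are "big" in the terminology of [Zh].

**Fact 4** [Gr, §2.3]. *Every closed embedded exact Lagrangian submanifold of $T^*T^3$ meets the zero section.*

We also use two standard lemmas.

**Lemma 2.1.** *Let $O$ be an open subset of a cooriented contact manifold $V$. Let $f_s:O\to V$, $s\in[0,1]$, be a smooth family of contact embeddings, with $f_0$ the inclusion. For every compact $C\subset O$, there is a compactly supported contact isotopy of $V$ that agrees with $f_s$ near $C$.*

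*Proof.* The contact Hamiltonian of $f_s$ is defined on the open set $\{(s,f_s(x))\}\subset[0,1]\times V$. Multiply it by a cutoff that is compactly supported in this set and equals $1$ near the trace of a compact neighbourhood of $C$. ∎

**Lemma 2.2.** *A symplectomorphism $j:(W,d\mu)\to(\mathbb C^N,d\lambda)$ is covered by a strict contactomorphism $(W\times S^1,\,dt+\mu)\to V_N$.*

*Proof.* Write $\mu-j^*\lambda=dF$ and take $(x,t)\mapsto(j(x),t+F(x))$. ∎

Finally, we record two identities. If $w_j=|w_j|e^{2\pi i\phi_j}$, then $\lambda=\sum r_j\,d\phi_j$. Writing $\lambda(w)$ for the pullback of $\lambda$ by a vector-valued function $w$, we have $\lambda(\rho w)=\rho^2\lambda(w)$ for every real function $\rho$.

## 3. Squeezing a ball into a cube

The part of the ball where $r_j\ge m$ has capacity less than $1$ in the remaining variables. On so small a set, a contact isotopy can have arbitrarily small conformal factor. Suspending that isotopy multiplies $r_j-m$ by this factor.

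**Lemma 3.1.** *Let $k\ge1$ and $O=B(1)\times S^1\subset V_k$. For every compact $C\subset O$ and every $\varepsilon>0$, there is a compactly supported contact isotopy $\psi_s$ of $O$, with $\psi_s^*\alpha=\kappa_s\alpha$, such that $0<\kappa_1<\varepsilon$ on $C$.*

*Proof.* The map
$$(w,t,\rho)\mapsto(z_0,\dots,z_k)=\rho\,\big(\pi^{-1/2}e^{2\pi it},\,w\big)$$
identifies $O\times(0,\infty)$ with the cone $\{|z_0|^2>|z_1|^2+\dots+|z_k|^2\}\subset\mathbb C^{k+1}$. It pulls $\lambda$ back to $\rho^2\alpha$.

Consider the real-linear flow
$$A_s(z)=(z_0\cosh s+\bar z_1\sinh s,\ \ z_1\cosh s+\bar z_0\sinh s,\ \ z_2,\dots,z_k).$$
It acts on the real and imaginary parts of $z$ by mutually inverse symmetric matrices, so it preserves $\lambda$. It preserves $|z_0|^2-|z_1|^2$, and hence the cone. It also commutes with positive scalings.

Therefore $A_s(y,\rho)=(f_s(y),\,q_s(y)\rho)$ for a flow $f_s$ on $O$, and $f_s^*\alpha=q_s^{-2}\alpha$. Here
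$$q_s=\frac{|z_0\cosh s+\bar z_1\sinh s|}{|z_0|}\ \ge\ \big(1-\sqrt\pi\,|w_1|\big)\cosh s .$$
The right side tends to infinity uniformly on $C$. Run the flow for a long time, rescale time to $[0,1]$, and apply Lemma 2.1 with $V=O$. ∎

The next lemma uses the suspension of a contact isotopy to $O\times T^*S^1$, as in the stabilization of [EP].

**Lemma 3.2.** *Under the hypotheses of Theorem B, for each $j\in\{1,\dots,n\}$ there is $h_j\in\mathcal G(V_n)$ such that:*

- (a) *$h_j$ is supported in $\mathcal O_j=\{\sum_{i\ne j}r_i<1\}\subset V_n$;*
- (b) *$h_j$ preserves $\{r_j\le m\}$ and $\{r_j>m\}$;*
- (c) *$h_j$ sends $(\overline{B(a)}\times S^1)\cap\{r_j\ge m\}$ into $\{r_j<b\}$.*

*Proof.* Let $w'\in\mathbb C^{n-1}$ denote the coordinates other than $w_j$. Let $O=B(1)\times S^1\subset V_{n-1}$, with contact form $\alpha'$. On $\mathcal O_j\cap\{w_j\ne0\}$, introduce the coordinates
$$y=(w',\,t+m\phi_j)\in O,\qquad \phi=\phi_j\in S^1,\qquad p=r_j-m\in(-m,\infty).$$
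They are well defined because $m$ is an integer. In these coordinates
$$\alpha=\alpha'+p\,d\phi .$$
Since $a-m<1$, the set $C=\{\pi|w'|^2\le a-m\}\times S^1$ is a compact subset of $O$. The set $(\overline{B(a)}\times S^1)\cap\{r_j\ge m\}$ lies in $\{y\in C,\ 0\le p<1\}$.

Apply Lemma 3.1 to $C$ with $\varepsilon=b-m$. Let $H_s(y)$ be the contact Hamiltonian of the resulting isotopy $\psi_s$. On $O\times S^1\times\mathbb R$, define
$$\Psi_s(y,\phi,p)=\big(\psi_s(y),\ \phi,\ \kappa_s(y)\,p\big).$$
Then $\Psi_s^*(\alpha'+p\,d\phi)=\kappa_s\,(\alpha'+p\,d\phi)$. Since $\phi$ is constant along trajectories, the contact Hamiltonian of $\Psi_s$ is again $H_s(y)$.

Let $\Lambda=\max_{s,y}\kappa_s(y)$, which is finite. Choose $\chi\in C_c^\infty((-m,\infty))$ equal to $1$ near $[0,\Lambda]$. The Hamiltonian $\chi(p)H_s(y)$ has compact support in our coordinate domain, so it extends by zero to $V_n$. Let $h_j$ be its time-one map. This gives (a).

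A trajectory of $\Psi_s$ starting in $\{0\le p\le1\}$ stays in $\{0\le p\le\Lambda\}$. Hence the new isotopy agrees with $\Psi_s$ on $\{0\le p\le1\}$. In particular it preserves the hypersurface $\{r_j=m\}\subset V_n$, and therefore each of its sides. This gives (b).

For $y\in C$ and $0\le p<1$, the final value of $p$ is $\kappa_1(y)p<b-m$. This gives (c). ∎

**Proof of Theorem B.** Let $h=h_n\circ\dots\circ h_1$, and let $x\in\overline{B(a)}\times S^1$.

Suppose first that $r_i(x)\le m$ for all $i$. Each $h_j$ sends $\overline{P(m)}\times S^1$ into itself. Indeed, a point of this set is either fixed or sent into $\mathcal O_j\cap\{r_j\le m\}$, where $r_i<1\le m$ for $i\ne j$. So $h(x)\in\overline{P(m)}\times S^1\subset P(b)\times S^1$.

Suppose now that $r_j(x)>m$ for some $j$. Then $x\in\mathcal O_j$. For $i\ne j$, the set $\{r_j>m\}$ is disjoint from $\mathcal O_i$, so $h_i$ fixes it pointwise. By (b), $h(x)=h_j(x)$. This point has $r_j<b$ by (c), and $r_i<1<b$ for $i\neq j$ by (a). ∎

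## 4. From lcs diffeomorphisms to contact isotopies

### 4.1 Contactization

The use of the contactization in lcs geometry follows [CM, BCS]. The point here is that every lcs diffeomorphism of $M_n$ lifts to it.

Let $W_n=M_n\times\mathbb R_p$, with contact form
$$\alpha_W=\alpha+d_\eta p=dt'+\lambda+p\,d\theta,\qquad t'=t+p\in S^1.\tag{3}$$

**Lemma 4.1.** *Every lcs diffeomorphism $\varphi$ of $M_n$ is covered by a contactomorphism $\Phi$ of $W_n$. Moreover, $\Phi^*[d\theta]=[d\theta]$.*

*Proof.* Write $\varphi^*\omega=e^g\omega$. We have $d\omega=\eta\wedge\omega$, and wedging with $\omega$ is injective on $1$-forms because $\dim M_n\ge4$. Differentiating the equation for $\varphi^*\omega$ therefore gives $\varphi^*\eta=\eta+dg$. This proves the assertion about $[d\theta]$.

By the identity $d_{\eta+dg}(e^g\,\cdot\,)=e^gd_\eta(\,\cdot\,)$, the $1$-form
$$\gamma=e^{-g}\varphi^*\alpha-\alpha$$
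satisfies $d_\eta\gamma=0$. Let $R_s$ be the rotation $\theta\mapsto\theta+s$, and set
$$S=\int_{-\infty}^0e^s\,R_s^*(\iota_{\partial_\theta}\gamma)\,ds .$$
Since $R_s$ is periodic in $s$, the integral converges locally uniformly with all derivatives. Using $d_\eta\iota_{\partial_\theta}+\iota_{\partial_\theta}d_\eta=\mathcal L_{\partial_\theta}+1$, we obtain
$$d_\eta S=\int_{-\infty}^0\frac{d}{ds}\big(e^sR_s^*\gamma\big)\,ds=\gamma .$$

Define $\Phi(x,p)=\big(\varphi(x),\,e^{g(x)}(p-S(x))\big)$. This is a diffeomorphism, and
$$\Phi^*\alpha_W=e^g(\alpha+\gamma)+e^g\,d_\eta(p-S)=e^g\alpha_W .\qquad∎$$

**Corollary 4.2.** *Suppose* (L) *holds for $(K,U)$. Then there are an open neighbourhood $K'$ of $K$ and a contactomorphism $f$ of $V_{n+1}$ such that*
$$f(K'\times\mathbb C\times S^1)\subset U\times\mathbb C\times S^1.\tag{4}$$

*Proof.* Let $\varphi$ realize (L). By compactness of the two circles, $\varphi(S^1\times K'\times S^1)\subset S^1\times U\times S^1$ for some open $K'\supset K$.

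Since $\Phi$ preserves $[d\theta]$, it lifts to a contactomorphism of the cover of $W_n$ on which $\theta$ is real-valued. By (3) and Lemma 2.2, this cover is $V_{n+1}$, with first $n$ coordinates $w$ and last coordinate $p+i\theta$. ∎

### 4.2 A product of prequantization spaces

We have no control over the support or isotopy class of $f$. To get around this, we use the commutator identity behind Whitehead's lemma in algebraic $K$-theory, on a suitable quotient of the contact product.

Fix $d\ge1$. Let $Y=\mathbb C^d\times\mathbb R$ be the universal cover of $V_d$, with deck transformation $T(x,t)=(x,t+1)$. On
$$J=Y\times Y\times(0,1)\ni(y_1,y_2,\tau),\qquad y_i=(x_i,t_i),$$
consider the form $\beta=\tau\alpha_1+(1-\tau)\alpha_2$, where $\alpha_i$ is $\alpha$ on the $i$-th factor. In the coordinates
$$X_1=\sqrt\tau\,x_1,\quad X_2=\sqrt{1-\tau}\,x_2,\quad t=\tfrac12(t_1+t_2),\quad u=t_1-t_2,\quad v=\tau-\tfrac12,$$
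it becomes
$$\beta=dt+v\,du+\lambda(X_1)+\lambda(X_2).\tag{5}$$
In particular, $\beta$ is a contact form.

Let $f_1,f_2$ be contactomorphisms of $Y$, with $f_i^*\alpha=e^{g_i}\alpha$. Define
$$(f_1*f_2)(y_1,y_2,\tau)=\Big(f_1(y_1),\ f_2(y_2),\ \frac{\tau e^{-g_1(y_1)}}{\Delta}\Big),\qquad\Delta=\tau e^{-g_1(y_1)}+(1-\tau)e^{-g_2(y_2)} .$$
Direct substitution gives $(f_1*f_2)^*\beta=\Delta^{-1}\beta$. The map $f_1*f_2$ multiplies $\tau/(1-\tau)$ by $e^{g_2(y_2)-g_1(y_1)}$. The chain rule for conformal factors therefore shows that $(f_1,f_2)\mapsto f_1*f_2$ is a group homomorphism.

The swap $\sigma(y_1,y_2,\tau)=(y_2,y_1,1-\tau)$ preserves $\beta$ and satisfies
$$\sigma\,(f_1*f_2)\,\sigma^{-1}=f_2*f_1.\tag{6}$$

The map $T*T$ is the translation $t\mapsto t+1$. Put $Q=J/\langle T*T\rangle$. By (6), $\sigma$ descends to $Q$.

**Lemma 4.3.** *There is a strict contactomorphism $Q\cong V_{2d+1}$ whose first $2d$ complex coordinates are $(X_1,X_2)$. The swap $\sigma$ is smoothly isotopic to the identity through contactomorphisms of $Q$.*

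*Proof.* The function
$$X_3=\tan(\pi v)+\frac{i}{\pi}\,u\cos^2(\pi v)$$
is a symplectomorphism from the strip $(\{|v|<\frac12\},\,dv\wedge du)$ onto $\mathbb C$. The first assertion follows from (5) and Lemma 2.2.

The swap sends $(X_1,X_2,u,v)$ to $(X_2,X_1,-u,-v)$. On $V_{2d+1}$ it therefore covers the unitary map $A(X_1,X_2,X_3)=(X_2,X_1,-X_3)$. Since it preserves the contact form, it has the form $(X,t)\mapsto(AX,t+c)$ for a constant $c$.

Choose a smooth path $A_s$ of unitary maps from the identity to $A$. Then $\sigma_s(X,t)=(A_sX,t+sc)$ is the required isotopy. ∎

To make $f*\mathrm{id}$ descend to $Q$, we need the following.

**Lemma 4.4.** *Every lift $\tilde f:Y\to Y$ of a contactomorphism of $V_d$ commutes with $T$.*

*Proof.* The lift normalizes $\langle T\rangle\cong\mathbb Z$, so $\tilde fT\tilde f^{-1}=T^{\pm1}$. Suppose the sign is negative. Then $\mathrm{id}*\tilde f$ induces a contactomorphism
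$$V_{2d+1}\cong Q\longrightarrow Q'=J/\langle T*T^{-1}\rangle .$$

The map $T*T^{-1}$ is the translation $u\mapsto u+2$. So on $Q'$ we have $u\in\mathbb R/2\mathbb Z$ and $t\in\mathbb R$. By (5), the maps
$$(X_1,X_2,u,v,t)\mapsto(e^{-s}X_1,\ e^{-s}X_2,\ u,\ e^{-2s}v,\ e^{-2s}t),\qquad s\ge0,$$
are contact embeddings of $Q'$ into itself. For large $s$, they send any given compact set into any given neighbourhood of the circle $\{X_1=X_2=0,\ v=t=0\}$.

Transport these maps to $V_{2d+1}$. The circle is compact, so it lies in $B(k)\times S^1$ for some integer $k\geq 1$. By Lemma 2.1, an element of $\mathcal G(V_{2d+1})$ then sends $\overline{B(k)}\times S^1$ into $B(k)\times S^1$. This contradicts Fact 1. ∎

### 4.3 Proof of Theorem C

Take $K'$ and $f$ from Corollary 4.2. Put $d=n+1$, and let $\mathrm{pr}:\mathbb C^d\to\mathbb C^n$ be the projection onto the first $n$ coordinates. Identify $Q$ with $V_{2n+3}$ by Lemma 4.3. The first $n$ coordinates of $V_{2n+3}$ are then $\mathrm{pr}\,X_1$.

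Let $\tilde f$ be a lift of $f$ to $Y$. By Lemma 4.4, $F=\tilde f*\mathrm{id}$ descends to a contactomorphism of $Q$. Put
$$G_s=F\,\sigma_s\,F^{-1}\sigma_s^{-1},\qquad s\in[0,1].$$
This is a contact isotopy of $Q$. We have $G_0=\mathrm{id}$ and, by (6), $G_1=\tilde f*\tilde f^{-1}$.

Next use the coordinates $(X_1,X_2,u,\tau,t_1)$ on $Q$, with $t_1\in S^1$. In them,
$$\beta=dt_1-(1-\tau)\,du+\lambda(X_1)+\lambda(X_2).$$
Hence the maps
$$E_s(X_1,X_2,u,\tau,t_1)=\big(X_1,\ X_2,\ e^su,\ 1-e^{-s}(1-\tau),\ t_1\big),\qquad s\ge0,$$
are strict contact embeddings $Q\to Q$. We have $E_0=\mathrm{id}$, and the image of $E_s$ lies in $\{\tau>1-e^{-s}\}$. Choose $s_0$ so large that $\tau^{-1/2}K\subset K'$ whenever $1-e^{-s_0}<\tau<1$.

Now follow a point of $Q$ with $\mathrm{pr}\,X_1\in K$.

1. After applying $E_{s_0}$, it satisfies $\mathrm{pr}\,x_1=\tau^{-1/2}\,\mathrm{pr}\,X_1\in K'$.
2. After then applying $G_1$, it satisfies $\mathrm{pr}\,x_1\in U$, by (4).
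3. Since $U$ is star-shaped and $0<\tau<1$, this last point satisfies $\mathrm{pr}\,X_1=\sqrt\tau\,\mathrm{pr}\,x_1\in U$.

Thus $G_s\circ E_{ss_0}$, $s\in[0,1]$, is a family of contact embeddings of $V_{2n+3}$ that starts at the identity. Its final map sends $K\times\mathbb C^{n+3}\times S^1$ into $U\times\mathbb C^{n+3}\times S^1$. Apply Lemma 2.1 to the compact set $K\times D\times S^1$. ∎

## 5. The obstructions

**Proposition 5.1.** *If $a\ge1$ and* (L) *holds for $(\overline{B(a)},Z(b))$, then $b>\lfloor a\rfloor$.*

*Proof.* Apply Theorem C with $D=\overline{B(a)}\subset\mathbb C^{n+3}$. The product $\overline{B(a)}\times D$ contains the closed ball of capacity $\lfloor a\rfloor$ in $\mathbb C^{2n+3}$. The set $Z(b)\times\mathbb C^{n+3}$ is the cylinder of capacity $b$ there. If $b\le\lfloor a\rfloor$, this contradicts Fact 1. ∎

**Proof of Theorem D.** *Step 1: stabilization.* By compactness, (L) also holds for $(\overline{cX},X')$ for some $c>1$. Choose $\ell>\max(1,\delta(cX))$. Let $N=2n+3$ and
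$$A=cX\times P(\ell)\subset\mathbb C^n\times\mathbb C^{n+3}.$$
This is a convex toric domain containing the closed unit-capacity ball of $\mathbb C^N$, and $\delta(A)=c^2\delta(X)$.

By Theorem C and compactness of $\overline A$, there are $h\in\mathcal G(V_N)$ and $\ell'>0$ with
$$h(\overline A\times S^1)\subset A'\times S^1,\qquad A'=X'\times P(\ell').\tag{7}$$
Since $\delta(A')\le\delta(X')$, it suffices to prove $\delta(A)\le\delta(A')$.

*Step 2: $A'$ contains $\overline{B(1)}$.* Let $\Omega'\subset\mathbb R^N$ define $A'$. Suppose some standard basis vector $e_j$ is not in $\Omega'$. By convexity and invariance under sign changes, $\Omega'$ then contains no point with $r_j\ge1$. So $A'\subset\{r_j<1\}$. After a permutation of coordinates, (7) contradicts Fact 1 with $k=1$.

Hence every $e_j$ lies in $\Omega'$, and convexity gives $\overline{B(1)}\subset A'$.

*Step 3: comparison.* Fact 3 now applies to both $A$ and $A'$. Together with (7), it shows that for all $k$ and all primes $q$,
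$$c_k(A')\le q\ \Longrightarrow\ c_k(A)\le q.\tag{8}$$

Let $\Omega$ define $A$. The function $v\mapsto\max_{r\in\overline\Omega}\langle v,r\rangle$ is continuous and homogeneous. By (2) and the minimax theorem,
$$\lim_{k\to\infty}\frac{c_k(A)}k=\min_{v\ge0,\ \sum v_j=1}\ \max_{r\in\overline\Omega}\,\langle v,r\rangle=\max_{r\in\overline\Omega}\min_jr_j=\delta(A).$$
The same holds for $A'$.

Suppose that $\delta(A')<\delta_0<\delta(A)$ for some $\delta_0$. Let $q$ tend to infinity through the primes, and put $k=\lfloor q/\delta_0\rfloor$. Then
$$\frac{c_k(A')}{q}\to\frac{\delta(A')}{\delta_0}<1,\qquad \frac{c_k(A)}{q}\to\frac{\delta(A)}{\delta_0}>1 .$$
This contradicts (8). ∎

## 6. The case $n=1$

By Fact 2, stabilization loses the information needed at small scales. We use instead the shape method of Sikorav [Si] and Eliashberg [El], applied to the end of $M_1$. Write $r=r_1$ and $\phi=\phi_1$.

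**Proposition 6.1.** *Let $a,b>0$. If an lcs diffeomorphism $\varphi$ of $M_1$ sends $\{r\le a\}$ into $\{r<b\}$, then $b>a$.*

*Proof.* By Lemma 4.1, $\varphi^{-1}$ lifts to a contactomorphism of $W_1$. That in turn lifts to a diffeomorphism $\Psi$ of the symplectization $\widehat W=W_1\times(0,\infty)_\rho$ preserving $\rho\,\alpha_W$.

On $\{r>0\}$, put $q=(t',\phi,\theta)\in T^3$ and $\xi=(\rho,\rho r,\rho p)$. By (3), $\rho\,\alpha_W=\xi\cdot dq$. For $R\ge0$, the set $\{r>R\}\subset\widehat W$ thus becomes
$$T^3\times\mathcal C_R\subset T^*T^3,\qquad\mathcal C_R=\{\xi\in\mathbb R^3:\xi_1>0,\ \xi_2>R\xi_1\}.$$

The function $r$ is proper on $M_1$, and $\Psi$ covers a diffeomorphism of $M_1$. So for every $R\ge0$ there is $R'$ with
$$\Psi^{\pm1}(T^3\times\mathcal C_{R'})\subset T^3\times\mathcal C_R.\tag{9}$$
The inclusions among the sets $T^3\times\mathcal C_R$ are homotopy equivalences. Hence $\Psi$ and $\Psi^{-1}$ induce mutually inverse automorphisms of $H^1(T^3;\mathbb Z)$. Identify $\xi\in\mathbb R^3$ with the class $[\xi\cdot dq]$, and let $L=(\Psi^*)^{-1}\in GL_3(\mathbb Z)$.

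*Claim.* Let $\mathcal A,\mathcal B\subset\mathcal C_0$, where $\mathcal A$ is convex and contains some $\mathcal C_R$. If $\Psi(T^3\times\mathcal A)\subset T^3\times\mathcal B$, then $L\mathcal A\subset\mathcal B$. The same holds with $\Psi^{-1}$ and $L^{-1}$.

To prove the claim, fix $\xi\in\mathcal A$. The map $e(q)=\Psi(q,\xi)$ is a Lagrangian embedding that pulls the canonical $1$-form back to $\xi\cdot dq$. The hypothesis on $\mathcal A$ gives $e^*=L^{-1}$ on $H^1$, so $e^*[L\xi\cdot dq]=[\xi\cdot dq]$. Translating $e(T^3)$ by $-L\xi$ in the fibres therefore yields an exact Lagrangian torus. By Fact 4, $e(T^3)$ meets $T^3\times\{L\xi\}$. Hence $L\xi\in\mathcal B$, as claimed.

Applied to (9), the claim gives $L^{\pm1}\mathcal C_{R'}\subset\mathcal C_R$. It follows that $L$ preserves
$$\bigcap_R\overline{\mathcal C_R}=\{\xi_1=0,\ \xi_2\ge0\},$$
and hence the plane $\{\xi_1=0\}$.

The map $L$ also preserves the plane $\{\xi_2=0\}$. Indeed, this plane is the image of the restriction map $H^1(\widehat W;\mathbb R)\to H^1(T^3;\mathbb R)$, and $\Psi$ is a diffeomorphism of all of $\widehat W$.

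Since both $L$ and $L^{-1}$ are integral, we conclude that $(L\xi)_1=\pm\xi_1$ and $(L\xi)_2=\pm\xi_2$.

Finally, $\varphi^{-1}$ sends $\{r\ge b\}$ into $\{r>a\}$. Apply the claim with $\mathcal A=\{\xi_1>0,\ \xi_2\ge b\xi_1\}$ and $\mathcal B=\mathcal C_a$. It gives
$$L(1,b,0)=(\pm1,\pm b,\ast)\in\mathcal C_a .$$
Both signs must be positive, and $b>a$. ∎

## 7. Proof of Theorem A

By (1), it suffices to show that the stated conditions imply (C₀), and that (L) implies the stated conditions.

*Sufficiency.* For $n\ge2$ and $a<1$, apply Fact 2. For $n\ge2$, $a\ge1$ and the entry $b>\lfloor a\rfloor$, apply Theorem B with $m=\lfloor a\rfloor$. In every other case, the stated inequality gives $K\subset U$, so the identity works.

*Necessity.* For $n=1$, balls, cubes and cylinders coincide, and Proposition 6.1 applies. Now let $n\ge2$ and $a\ge1$, and assume (L).

- If $K=\overline{B(a)}$ and $U$ is $P(b)$ or $Z(b)$, Proposition 5.1 gives $b>\lfloor a\rfloor$.
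- If $U=B(b)$, apply Theorem D, using $\delta(B(c))=c/n$ and $\delta(P(c))=c$. It gives $b>a$ for $K=\overline{B(a)}$, and $b>na$ for $K=\overline{P(a)}$.
- If $K=\overline{P(a)}$ and $U$ is $P(b)$ or $Z(b)$, then by compactness (L) holds with target $X'=Z(b)\cap P(\ell)$ for large $\ell$. This is a convex toric domain with $\delta(X')\le b$, so Theorem D gives $b>a$. ∎
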